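\documentclass[a4paper, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{mathtools, amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\harm}{\mathcal{H}}
\newcommand{\mchi}{\chi_{\rm m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textit{#1}}
\DeclareMathOperator{\Var}{Var}

\title{Simplex-avoiding sets for simplices of almost full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05D10, 33C45, 52C10, 60E15}

\begin{document}

\begin{abstract}
  We show that the largest measure of a subset of~$S^{n-1}$ containing no
  orthonormal basis tends to~$0.6826\ldots$, and that quadratic forms of
  trace zero are essentially the only obstruction.  We also find the limit
  when $\theta n$ pairwise orthogonal vectors are forbidden, for
  every~$\theta \in (0,1)$.  As an application to Euclidean Ramsey theory
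  we prove that for every~$r$ there is~$j$ such that, for all~$k$, every
  measurable $r$-coloring of~$\R^{k+j}$ contains a monochromatic regular
  unit simplex with~$k$ vertices.
\end{abstract}

\maketitle


\section{Introduction}

Extensions of the Lovász theta number to infinite graphs bound the density
of sets that avoid a given distance.  Castro-Silva, Oliveira, Slot, and
Vallentin~\cite{COSV} carried this method over to sets that avoid a regular
simplex with~$k$ vertices.  Their bound is recursive: once a vertex is
fixed, the others lie on a sphere of one dimension less.  For fixed~$k$ it
gives exponential decay of the density in~$\R^n$.  Each step of the
recursion adds an error, however, and when~$k$ is comparable to the
dimension~$n$ these errors add up to a constant.

We will see that the errors come from quadratic forms, and that once
quadratic forms are accounted for the recursion can be run through all but
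a bounded number of dimensions.  An absorption argument then takes care of
the last dimensions.  This leads to asymptotically sharp results for
simplices that span, or almost span, the whole space.


\subsection{Unit sphere}

A \defi{$(k,t)$-simplex} consists of~$k$ points of~$S^{n-1}$ with pairwise
inner product~$t$.  Following~\cite{COSV}, we write~$\alpha(S^{n-1},k,t)$
for the supremum of~$\omega(I)$ over the measurable
sets~$I \subseteq S^{n-1}$ that contain no such simplex; here~$\omega$ is
the uniform probability measure.

The classical case is~$t = 0$.  For~$k = 2$ this is Witsenhausen's problem,
and a proof of Kalai's double-cap conjecture for it was recently given by
Ibiapina, Gomes, Pio, Belo, and Ferreira~\cite{IGPBF}.  For general~$k$ the
recursive theta number equals~$(k-1)/n$.  Zakharov~\cite{Zakharov} proved
that
\[
  \alpha(S^{n-1},k,0) \leq \exp(-c\min\{n^{1/2}, n/k\})
\]
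for an absolute constant~$c > 0$.  In particular, sets with no orthonormal
basis have measure bounded away from~$1$; the best constant was left open.
For the case~$k = n = 3$, see Czifra, Dúcz, Madarasi, Varga, and
Zsámboki~\cite{CDMVZ}.

There are two simple constructions.  By Parseval's identity the band
$\{x : x_1^2 < 1/n\}$ contains no orthonormal basis, and by Bessel's
inequality the set $\{x : x_1^2 + \cdots + x_j^2 > j/k\}$ contains no~$k$
orthonormal vectors.  We prove that these are asymptotically optimal.
Let~$G_0$, $G_1$, \dots\ be independent standard Gaussian variables and
write~$Q_j = G_1^2 + \cdots + G_j^2$.

\begin{theorem}
  \label{thm:limits}
  As~$n \to \infty$:
  \begin{itemize}
  \item[(i)] $\alpha(S^{n-1}, n, 0) \to \Pr(Q_1 < 1) = 0.6826\ldots$;

  \item[(ii)] if~$k/n \to \theta \in (0,1)$, then
    $\alpha(S^{n-1}, k, 0) \to \max_{j \geq 1} \Pr(Q_j > j/\theta)$.
  \end{itemize}
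\end{theorem}

For~$\theta < 0.6508\ldots$ the maximum in~(ii) is attained at~$j = 1$,
that is, by a double cap.  The optimal~$j$ tends to infinity
as~$\theta \to 1$, and the maximum then tends to~$1/2$.

The band also appears in the partial Kochen--Specker coloring of
Appleby~\cite{Appleby}, which Granström~\cite{Granstrom} extended to all
dimensions.  Such a coloring consists of a set with no orthonormal basis
and a set with no orthogonal pair.  The latter has measure at most~$1/n$,
so by~(i) the construction is asymptotically best possible.

Behind~(i) is a structure theorem.  If~$q$ is a quadratic form of trace
zero, then its values on an orthonormal basis sum to zero, so~$\{q < 0\}$
contains no such basis.  In high dimension there is essentially no other
obstruction.

\begin{theorem}
  \label{thm:structure}
  For every~$\eps > 0$ and all large enough~$n$ the following holds.  If a
  measurable set~$I \subseteq S^{n-1}$ contains no orthonormal basis, then
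  there is a nonzero quadratic form~$q$ of trace zero such
  that~$\omega(I \cap \{q > 0\}) \leq \eps$.
\end{theorem}


\subsection{Euclidean space}

A \defi{unit $k$-simplex} consists of~$k$ points at pairwise distance~$1$.
Let~$\alpha(\R^n,k)$ be the supremum of the upper densities, taken along
the cubes~$[-T,T]^n$, of the measurable subsets of~$\R^n$ that contain no
unit $k$-simplex.

Here, and on the sphere when~$t > 0$, the center of the simplex is free to
move.  As a result the density is small as soon as the simplex has a large
enough constant codimension.

\begin{theorem}
  \label{thm:decay}
  For every~$\delta > 0$:
  \begin{itemize}
  \item[(i)] if~$t \in (0,1)$, then there is~$j = j(\delta,t)$ such that
    $\alpha(S^{n-1},k,t) \leq \delta$ whenever~$2 \leq k \leq n - j$;

  \item[(ii)] there is~$j = j(\delta)$ such
    that~$\alpha(\R^n,k) \leq \delta$ whenever~$2 \leq k \leq n - j$.
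  \end{itemize}
\end{theorem}

Part~(i) is sharp: for fixed~$t \in (0,1)$ and~$n \to \infty$, we
have~$\alpha(S^{n-1},k,t) \to 0$ if and only if~$n - k \to \infty$
(see~\S\ref{sec:decay}).


\subsection{Euclidean Ramsey theory}

Let~$\chi(\R^n,k)$ be the least number of colors in a coloring of~$\R^n$
with no monochromatic unit $k$-simplex, and let~$\mchi(\R^n,k)$ be the same
number for measurable colorings.  Frankl and Rödl~\cite{FR} showed
that~$\chi(\R^n,k)$ grows exponentially in~$n$ for each fixed~$k$.  In the
measurable setting, the recursive theta number gives
\[
  \mchi(\R^n,k) \geq \Bigl(1 + \frac{1}{9(k-1)^2} + o(1)\Bigr)^n.
\]
Kupavskii, Sagdeev, and Zakharov~\cite{KSZ} later proved that
$\chi(\R^n,k) \geq (1.239\ldots + o(1))^{n/k}$.  Further results for
fixed~$k$ are due to Guruswami and Li~\cite{GL} on the sphere and to
Davies~\cite{Davies} for~$k = 2$.

These bounds give nothing when~$n$ is close to~$k$.
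Since~$\mchi(\R^n,k) \geq 1/\alpha(\R^n,k)$, it follows from
Theorem~\ref{thm:decay} that for every~$r$ there is~$j$ such that
\[
  \mchi(\R^{k+j}, k) > r \qquad\text{for all~$k \geq 2$.}
\]
So a regular simplex is measurably Ramsey in a dimension that exceeds its
own by an amount depending only on the number of colors.  Our proofs use
measurability throughout, and they do not decide
whether~$\alpha(\R^n, n+1) \to 0$.

Several ingredients are borrowed.  Passing to the sphere orthogonal to a
chosen vertex is the recursion of~\cite{COSV}.  Klartag and Regev~\cite{KR}
and Zakharov~\cite{Zakharov} combined the spherical Radon transform with
hypercontractivity, and both saw the special role of degree~$2$.  The
absorbing method is due to Rödl, Ruciński, and Szemerédi~\cite{RRS}; our
way of enlarging absorbers is close to that of Lo and Markström~\cite{LM}.
The sets~$\{q < 0\}$ are analogues of the space barriers for hypergraph
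matchings~\cite{KM}.  To exclude analogues of divisibility barriers we use
the connectedness of the rotation group, in the spirit of Kemperman's
inequality~\cite{Kemperman}.


\subsection{Notation and preliminaries}

For a subspace~$E \subseteq \R^n$ of dimension~$d \geq 3$, let~$S(E)$ be
its unit sphere and~$\omega_E$ the uniform probability measure on it.  We
write~$f_E = \int f\,d\omega_E$, and norms of functions on~$S(E)$ refer
to~$\omega_E$.  The characteristic function of~$I$ is~$\chi_I$.  By inner
regularity we may assume that all sets are Borel.  Random vectors, bases,
and subspaces are uniformly distributed unless stated otherwise.

Let~$\harm_i$ be the space of spherical harmonics of degree~$i$ on~$S(E)$,
and let~$P^d_i$ be the corresponding ultraspherical polynomial,
with~$P_i^d(1) = 1$; for background see~\cite[Chapters~6 and~9]{AAR}.
Averaging over~$\{y : x \cdot y = s\}$ acts on~$\harm_i$ as multiplication
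by~$P^d_i(s)$.  The projection onto~$\harm_i$ has kernel~$Z^d_i(x\cdot y)$,
where~$Z^d_i = (\dim \harm_i) P^d_i$ has leading
coefficient~$d(d+2)\cdots(d+2i-2)/i!$.

In particular, the \defi{Radon transform}~$Rf(x) = f_{E \cap x^\perp}$ has
eigenvalues~$P^d_i(0)$.  These vanish for odd~$i$, and
\begin{equation}
  \label{eq:eigen}
  |P^d_2(0)| = \frac{1}{d-1}, \qquad
  |P^d_i(0)| \leq \frac{3}{d^2-1} \quad\text{for~$i \geq 4$.}
\end{equation}
Hence
\begin{equation}
  \label{eq:radon}
  \|Rf - f_E\|_2 \leq \|f\|_2/(d-1).
\end{equation}

A homogeneous polynomial~$q$ of degree~$i$ satisfies
\begin{equation}
  \label{eq:hyper}
  \|q\|_4 \leq 3^{i/2} \|q\|_2,
\end{equation}
and there is an absolute constant~$C$ such that, for every nonzero
quadratic form~$q$ and every~$s > 0$,
\begin{equation}
  \label{eq:cw}
  \omega_E(\{|q| \leq s\|q\|_2\}) \leq C s^{1/2}.
\end{equation}
For the Gaussian measure these are the hypercontractive
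inequality~\cite[Theorem~5.10]{Janson} and the Carbery--Wright
inequality~\cite[Theorem~8]{CW}.  They pass to the sphere because the
length and the direction of a Gaussian vector are independent.

Finally, we need the following mixing lemma.  It implies that bounded
functions of disjoint parts of a random orthonormal system of bounded size
are asymptotically independent, uniformly in the functions.

\begin{lemma}
  \label{lem:mixing}
  Let~$X$ be the first~$a$ and~$Y$ the last~$b$ vectors of a random
  orthonormal system of~$a+b \leq n-2$ vectors in~$\R^n$.  If~$g(Y)$ is
  square-integrable, then
  \[
    \Var \Ex[g(Y) \mid X] \leq \frac{ab}{(n-a-b)^2}\, \Ex\, g(Y)^2.
  \]
\end{lemma}

\begin{proof}
Reveal the vectors of~$X$ one at a time and consider the martingale of
conditional expectations of~$g(Y)$.  If~$b = 1$, then by~\eqref{eq:radon}
its $i$th increment has second moment at most~$\Ex g^2/(n-i)^2$, so the
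variance is at most~$a\Ex g^2/(n-a)^2$.  The conditional expectations in
the two directions are adjoint operators, so for~$a = 1$ we get the
bound~$b\Ex g^2/(n-b)^2$.  In general, bound each increment by the
case~$a = 1$, applied in the orthogonal complement of the vectors already
revealed.
\end{proof}


\section{A recursion for isotropic weights}
\label{sec:recursion}

Denote by~$\Pi_E$ the orthogonal projection
onto~$\harm_0 \oplus \harm_2$, the space of quadratic forms on~$S(E)$.  A
\defi{weight} is a bounded nonnegative Borel function~$w$.  Its
\defi{defect} on~$E$ is
\[
  D_E(w) = \|\Pi_E(w - 1)\|_2,
\]
and~$w$ is \defi{isotropic} on~$E$ if the defect is zero.  An isotropic
weight~$v$ is a probability density, and by~\eqref{eq:eigen} it satisfies
\begin{equation}
  \label{eq:drift}
  \Bigl|\int v\, Rf\, d\omega_E - f_E\Bigr|
  \leq \frac{3}{d^2-1} \|v\|_2 \|f\|_2
\end{equation}
for every~$f \in L^2$.  Unlike the error in~\eqref{eq:radon}, this error is
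summable over~$d$.  This is what lets us build an almost complete basis one
vector at a time.

\begin{theorem}
  \label{thm:recursion}
  For every~$L \geq 1$ and~$\eps \in (0,1)$ there are~$\eta > 0$ and an
  integer~$m$ with the following property.  Let~$E$ have dimension~$d > m$,
  let~$w \leq L$ be a weight on~$S(E)$, and let~$I$, $B \subseteq S(E)$.
  If $D_E(w)^2 + m\,\omega_E(B) \leq \eta$, then~$E$ has an orthonormal
  basis~$x_1$, \dots,~$x_d$ such that:
  \begin{itemize}
  \item[(i)] $w(x_i) > 0$ for~$i \leq d - m$;
  \item[(ii)] $x_i \notin B$ for~$i > d - m$;
  \item[(iii)] at least~$(d-m)\int_I w\,d\omega_E - \eps d$ of the vectors
    lie in~$I$.
  \end{itemize}
\end{theorem}

The proof requires two lemmas.  The first says that a small defect can be
corrected, the second that the defect grows slowly.

\begin{lemma}
  \label{lem:correct}
  For every~$L \geq 1$ there is~$c \in (0,1/2]$ such that, if~$w \leq L$ is
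  a weight with~$D_E(w) \leq c$, then there is an isotropic weight~$v$
  on~$E$ with $|v - w| \leq c^{-1} D_E(w)\, w$.
\end{lemma}

\begin{proof}
Choose~$s \in (0,1)$ with~$LCs^{1/2} \leq 1/4$, where~$C$ is as
in~\eqref{eq:cw}, and set~$c = s/4$.  Since~$w_E \geq 1 - D_E(w) \geq 1/2$,
every quadratic form~$q$ satisfies
\[
  \int w|q|\,d\omega_E \geq s\|q\|_2 (w_E - LCs^{1/2}) \geq c\|q\|_2.
\]
The left-hand side is the support function of the compact convex set
$\{\Pi_E(w\psi) : |\psi| \leq 1\}$, so this set contains the ball of
radius~$c$ in~$\harm_0 \oplus \harm_2$.  Hence there is~$\psi$
with $|\psi| \leq D_E(w)/c$ and~$\Pi_E(w\psi) = -\Pi_E(w-1)$.
Take~$v = w(1 + \psi)$.
\end{proof}

\begin{lemma}
  \label{lem:step}
  Let~$d = \dim E \geq 4$ and~$L \geq 1$.  If~$w \leq L$ is a weight
  and~$v \leq 2L$ is an isotropic weight on~$E$, then
  \[
    \int v(x)\, D_{E \cap x^\perp}(w)^2\, d\omega_E(x)
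    \leq D_E(w)^2 + \frac{88L^3}{d^2-1}.
  \]
\end{lemma}

\begin{proof}
Write~$w - 1 = g + r$ with~$g = \Pi_E(w-1)$, so~$\|g\|_2$,
$\|r\|_2 \leq L$.  The restriction of~$g$ to~$F = E \cap x^\perp$ is a
quadratic form, whence
\[
  D_F(w)^2 = R(g^2 + 2gr)(x) + \|\Pi_F r\|_2^2.
\]
The function~$g^2 + 2gr = 2g(w-1) - g^2$ has mean~$D_E(w)^2$ and,
by~\eqref{eq:hyper}, norm at most~$11L^2$.  By~\eqref{eq:drift} the first
term then contributes at most $D_E(w)^2 + 66L^3/(d^2-1)$.  So it suffices
to show that
\begin{equation}
  \label{eq:leak}
  \int \|\Pi_F r\|_2^2\, d\omega_E(x) \leq \frac{11}{d^2-1}\|r\|_2^2.
\end{equation}

The kernel of~$\Pi_F$ is~$\frac12(d^2-1)(y \cdot y')^2 - \frac12(d-1)$.
With~$r_{ab}(y) = r(y)y_ay_b$, in orthonormal coordinates on~$E$, this
gives
\[
  \|\Pi_F r\|_2^2 \leq \frac{d^2-1}{2} \sum_{a,b} Rr_{ab}(x)^2.
\]
Each~$r_{ab}$ has mean zero, and~$\sum_{a,b} \|r_{ab}\|_2^2 = \|r\|_2^2$.
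The squared norms of the components of the~$r_{ab}$ in~$\harm_2$ add up to
\[
  \iint r(y) r(y')\, (y \cdot y')^2 Z^d_2(y \cdot y')\,
  d\omega_E(y)\, d\omega_E(y') \leq \frac{12}{(d+4)(d+6)}\|r\|_2^2.
\]
Indeed, $s^2 Z_2^d(s) - 12 Z_4^d(s)/((d+4)(d+6))$ is an even polynomial of
degree at most~$2$, and~$r$ is orthogonal to~$\harm_0 \oplus \harm_2$.
Now~\eqref{eq:eigen} bounds the left-hand side of~\eqref{eq:leak} by
\[
  \frac{d^2-1}{2}\biggl(\frac{12}{(d-1)^2(d+4)(d+6)}
  + \frac{9}{(d^2-1)^2}\biggr)\|r\|_2^2 \leq \frac{11}{d^2-1}\|r\|_2^2.
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recursion}]
Let~$c$ be given by Lemma~\ref{lem:correct} and choose~$\gamma \in (0,c^2]$
with $(1 + L/c)\gamma^{1/2} \leq \eps/2$.  Write~$f = w\chi_I$, $a = f_E$,
and~$a' = \max\{a - \eps/2, 0\}$.  For a subspace~$F \subseteq E$ set
\[
  \Psi(F) = D_F(w)^2 + (f_F - a)^2 + m\,\omega_F(B),
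\]
where~$m \geq 3$ will be fixed below.

Suppose that~$\dim F = e > m$ and~$\Psi(F) \leq \gamma$.
Lemma~\ref{lem:correct} gives an isotropic weight~$v \leq 2w$ on~$F$ with
$\int_I v\,d\omega_F \geq f_F - L\gamma^{1/2}/c$,
so~$\int_I v\,d\omega_F \geq a'$.  Pick~$x \in S(F)$ with density~$v$.  We
claim that
\[
  \Ex\,\Psi(F \cap x^\perp) \leq \Psi(F) + C_1 m^{1/2}/e^2,
\]
where~$C_1$ depends only on~$L$.  For the first term of~$\Psi$ this is
Lemma~\ref{lem:step}.  For the second, expand~$(Rf(x) - a)^2$ around~$f_F$,
and use~\eqref{eq:drift} for the cross term and~\eqref{eq:radon}
for~$(Rf(x) - f_F)^2$.  The third term increases by at
most~$6Lm\,\omega_F(B)^{1/2}/(e^2-1)$ by~\eqref{eq:drift},
and~$m\,\omega_F(B) \leq 1$.  So the claim holds, and there is~$x \in S(F)$
with~$w(x) > 0$ and
\[
  \Psi(F \cap x^\perp) + \frac{\gamma}{2d}(a' - \chi_I(x))
  \leq \Psi(F) + C_1 m^{1/2}/e^2.
\]

Take~$\eta = \eps\gamma/8$ and~$m \geq 3$ with~$C_1m^{-1/2} \leq \eta$.
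Start from~$F_0 = E$, choose~$x_i \in S(F_{i-1})$ as above, and
set~$F_i = F_{i-1} \cap x_i^\perp$.  If~$N_i$ of the first~$i$ vectors lie
in~$I$, then
\[
  \Psi(F_i) + \frac{\gamma}{2d}(ia' - N_i) \leq 2\eta = \eps\gamma/4.
\]
Since~$N_i \leq d$, this gives~$\Psi(F_i) \leq \gamma$, so we can continue
until~$i = d - m$.  Since~$\Psi \geq 0$, it also
gives~$N_{d-m} \geq (d-m)a' - \eps d/2$, which implies~(iii).  Finally, the
last subspace~$F$ has dimension~$m$ and~$m\,\omega_F(B) < 1$, so a random
orthonormal basis of~$F$ misses~$B$ with positive probability.
\end{proof}


\section{Basis-avoiding sets on the sphere}
\label{sec:bases}

Theorem~\ref{thm:recursion} leaves~$m$ vectors outside the support of the
weight.  In this section we get rid of them.

\begin{theorem}
  \label{thm:basis}
  For every~$L \geq 1$ and all large enough~$n$, if a measurable
  set~$I \subseteq S^{n-1}$ supports an isotropic weight~$w \leq L$,
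  then~$I$ contains an orthonormal basis of~$\R^n$.
\end{theorem}

The structure theorem follows by separation.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Suppose that~$\omega(I \cap \{q > 0\}) > \eps$ for every
nonzero~$q \in \harm_2$.  Let~$W$ be the set of probability
densities~$w \leq \chi_I/\eps$.  Its projection to~$\harm_2$ is nonempty,
compact, and convex.  If the projection missed the origin, then some
nonzero~$q \in \harm_2$ would have~$\int wq\,d\omega < 0$ for
all~$w \in W$.  This fails for the normalized characteristic function
of~$I \cap \{q > 0\}$.  So~$W$ contains an isotropic weight, and
Theorem~\ref{thm:basis} applies with~$L = 1/\eps$.
\end{proof}

The basic move in the proof of Theorem~\ref{thm:basis} is to rotate two
vectors of a basis in their plane.  A \defi{random
  quadruple}~$(x,x',y,y')$ consists of two independent random orthonormal
bases~$(x,x')$ and~$(y,y')$ of the same random plane.
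For~$B \subseteq S^{n-1}$ write
\[
  \nu_B(x) = \Pr(x', y, y' \in B \mid x).
\]
The next lemma shows that no set of intermediate measure is almost closed
under completing quadruples.

\begin{lemma}
  \label{lem:expansion}
  For all~$\delta$, $\eps > 0$ there are~$\eta$, $\beta > 0$ such that, for
  large enough~$n$, if~$\delta \leq \omega(B) \leq 1 - \eps$, then the set
  $X = \{x \notin B : \nu_B(x) \geq \eta\}$ has measure at least~$\beta/2$.
\end{lemma}

\begin{proof}
We first show that a quadruple rarely has two points in a small set.
Let~$Y$ have measure~$\beta$.  By~\eqref{eq:radon} we
have~$\Pr(x, x' \in Y) \leq \beta^2 + \beta/(n-1)$.  The angle between~$x$
and~$y$ is uniform, so
\[
  \Pr(x, y \in Y) = \sum_{i \geq 0} \mu_i \|h_i\|_2^2,
  \qquad \mu_i = \frac1\pi \int_0^\pi P^n_i(\cos\phi)\, d\phi,
\]
where~$h_i$ is the component of~$\chi_Y$ in~$\harm_i$.  We
have~$\mu_i = 0$ for odd~$i$.  With~$\lambda = (n-2)/2$, the cosine
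expansion of the ultraspherical polynomials~\cite[\S6.4]{AAR} gives
\[
  \mu_{2l} = \binom{2l}{l} \frac{(\lambda)_l^2}{(2\lambda)_{2l}}
  \leq \binom{2l}{l}4^{-l} \leq (2l)^{-1/2} \qquad\text{for~$l \geq 1$.}
\]
By Hölder's inequality and~\eqref{eq:hyper} we have
$\|h_i\|_2^2 = \int_Y h_i\,d\omega \leq \beta^{3/4}3^{i/2}\|h_i\|_2$.  So
for every integer~$J \geq 1$,
\[
  \Pr(x, y \in Y) \leq \beta\,(3^{J+1}\beta^{1/2} + J^{-1/2}).
\]
Set~$\eta = \delta^4/64$.  Choosing first~$J$,
then~$\beta \leq \eps\delta^4/8$, and then~$n$, we can ensure that every
set~$Y$ of measure~$\beta$ satisfies
\begin{equation}
  \label{eq:small-set}
  \Pr(\text{$x \in Y$ and one of~$x'$, $y$, $y'$ lies in~$Y$})
  \leq \eta\beta/2.
\end{equation}

Next we find a subset of~$B$ all of whose points lie in many quadruples.
Let~$T(B)$ be the probability that all four points lie in~$B$.  By the
Cauchy--Schwarz inequality and~\eqref{eq:radon}, for large~$n$ we have
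$T(B) \geq \Pr(x, x' \in B)^2 \geq \delta^4/4$.  Set~$C_0 = B$ and
\[
  C_{i+1} = \{x \in C_i : \nu_{C_i}(x) \geq 2\eta\},
  \qquad C = \bigcap_i C_i.
\]
The four points of a quadruple play symmetric roles, so
$T(C_i) - T(C_{i+1}) \leq 8\eta\,\omega(C_i \setminus C_{i+1})$.
Hence~$\omega(C) \geq T(C) \geq \delta^4/8$.  By dominated
convergence,~$\nu_C \geq 2\eta$ on~$C$.

Now rotate~$C$.  The function~$U \mapsto \omega(UC \setminus B)$ is
continuous on~$\mathrm{SO}(n)$, it vanishes at the identity, and its mean
is~$\omega(C)(1 - \omega(B)) \geq \beta$.  Since the group is connected,
there is~$U$ such that~$Y = UC \setminus B$ has measure exactly~$\beta$.
If~$x \in Y \setminus X$, then~$\nu_{UC}(x) \geq 2\eta$
and~$\nu_B(x) < \eta$.  So, with conditional probability at least~$\eta$,
the other three points lie in~$UC$ but not all in~$B$, and then one of them
lies in~$Y$.  By~\eqref{eq:small-set} we
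get~$\eta(\beta - \omega(X)) \leq \eta\beta/2$, as required.
\end{proof}

Fix a $\sigma$-compact set~$I \subseteq S^{n-1}$.  Call a subspace
\defi{good} if it has an orthonormal basis contained in~$I$; the zero
subspace is good.  An orthogonal sum of good subspaces is good, and the
good subspaces of each dimension form a Borel set.  A subspace~$V$
\defi{absorbs} a unit vector~$x \perp V$ if both~$V$ and~$V \oplus \R x$
are good.  Let~$p_M(x)$ be the probability that a random $M$-dimensional
subspace of~$x^\perp$ absorbs~$x$, so~$p_0 = \chi_I$.

\begin{lemma}
  \label{lem:absorb}
  For all~$\delta$, $\eps > 0$ there are~$M_*$ and~$c > 0$ such that, for
  large enough~$n$, if~$\omega(I) \geq \delta$,
  then~$\omega(\{p_M \geq c\}) > 1 - \eps$ for some~$M \leq M_*$.
\end{lemma}

\begin{proof}
Fix~$M$.  Below,~$o(1)$ denotes a quantity whose mean absolute value tends
to zero as~$n \to \infty$, uniformly in~$I$.

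An absorber of~$x$ remains an absorber if we add vectors of~$I$ orthogonal
to it, to~$x$, and to each other.  So by Lemma~\ref{lem:mixing},
\begin{equation}
  \label{eq:pad}
  p_{3M+1}(x) \geq \delta^{2M+1} p_M(x) - o(1).
\end{equation}

Next take a random quadruple and three random $M$-dimensional
subspaces~$V_1$, $V_2$, $V_3$, orthogonal to its plane and to each other.
Given~$x$, the subspace
\[
  V = \R x' \oplus V_1 \oplus V_2 \oplus V_3
\]
is uniformly distributed in~$x^\perp$.  If~$V_1$, $V_2$, $V_3$ absorb~$x'$,
$y$, $y'$ respectively, then~$V$ absorbs~$x$, because
\[
  V = (\R x' \oplus V_1) \oplus V_2 \oplus V_3, \qquad
  V \oplus \R x = V_1 \oplus (\R y \oplus V_2) \oplus (\R y' \oplus V_3).
\]
Given the quadruple, these three events are independent up to an
error~$o(1)$, by Lemma~\ref{lem:mixing} applied in the orthogonal
complement of the plane.  The conditional probability of the first event
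is~$p_M(x') + o(1)$, by the same lemma applied in~$(x')^\perp$ to the
vector~$x$ and a basis of~$V_1$.  The other two events are similar.  Hence
\begin{equation}
  \label{eq:close}
  p_{3M+1}(x) \geq \Ex[p_M(x')p_M(y)p_M(y') \mid x] - o(1).
\end{equation}

Let~$\eta$, $\beta$ be given by Lemma~\ref{lem:expansion}.  Set~$M_0 = 0$,
$c_0 = 1$, and
\[
  M_{i+1} = 3M_i + 1, \qquad
  c_{i+1} = \tfrac12 \min\{\delta^{2M_i+1}c_i,\ \eta c_i^3\}, \qquad
  B_i = \{p_{M_i} \geq c_i\}.
\]
Then~$B_0 = I$.  By~\eqref{eq:pad} and~\eqref{eq:close}, the set~$B_{i+1}$
contains~$B_i \cup \{\nu_{B_i} \geq \eta\}$ up to a set of measure~$o(1)$.
So for large~$n$ we have~$\omega(B_{i+1}) \geq \omega(B_i) + \beta/4$ as
long as~$\omega(B_i) \leq 1 - \eps$ and~$i \leq 4/\beta$.  It follows
that~$\omega(B_i) > 1 - \eps$ for some~$i \leq 4/\beta$.
\end{proof}

We can now set absorbers aside, run the recursion, and absorb what is left.

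\begin{proof}[Proof of Theorem~\ref{thm:basis}]
After deleting a null set, we may assume that~$I$ is $\sigma$-compact and
that~$w$ vanishes outside~$I$.  Note that~$\omega(I) \geq 1/L$.  Let~$\eta$
and~$m$ be given by Theorem~\ref{thm:recursion} for~$L$ and~$1/2$.  Apply
Lemma~\ref{lem:absorb} with~$\delta = 1/L$ and~$\eps = \eta/(4m)$ to
get~$M$ and~$c$.  Choose~$K$ so that a binomial variable with
parameters~$K$ and~$c$ is less than~$m$ with probability at most~$\eps$.
All these constants are bounded in terms of~$L$.

Let~$V_1$, \dots,~$V_K$ be random pairwise orthogonal $M$-dimensional
subspaces and let~$E$ be the orthogonal complement of their sum.
Let~$\mathcal{S}$ be the event that all the~$V_i$ are good, and let~$B$ be
the set of points of~$S(E)$ absorbed by fewer than~$m$ of them.

Pick a random~$x \in S(E)$.  Then~$x$ is uniform on~$S^{n-1}$ and,
given~$x$, the~$V_i$ are random in~$x^\perp$.  By Lemma~\ref{lem:mixing},
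the information of whether each~$V_i$ is good and whether it absorbs~$x$ is
asymptotically independent over~$i$, uniformly in~$x$.  So
if~$p_M(x) \geq c$, then
\[
  \Pr(\mathcal{S} \mid x) \geq c^K - o(1) \qquad\text{and}\qquad
  \Pr(\mathcal{S},\ x \in B \mid x) \leq \eps \Pr(\mathcal{S} \mid x) + o(1).
\]
The same lemma gives
$\Pr(\mathcal{S},\ p_M(x) < c) \leq \eps\Pr(\mathcal{S}) + o(1)$.
Thus~$\Pr(\mathcal{S})$ is bounded away from zero
and~$\Ex[\omega_E(B) \mid \mathcal{S}] \leq 2\eps + o(1)$.  Moreover,~$KM$
applications of Lemma~\ref{lem:step} with~$v = 1$ show
that~$\Ex\, D_E(w)^2 = o(1)$.  So for large~$n$ we can fix good
subspaces~$V_1$, \dots,~$V_K$ such that
\[
  D_E(w)^2 + m\,\omega_E(B) \leq \eta.
\]

By Theorem~\ref{thm:recursion}, there is an orthonormal basis of~$E$ whose
last~$m$ vectors lie outside~$B$ and whose other vectors lie in~$I$.  Each
of the last~$m$ vectors is absorbed by at least~$m$ of the~$V_i$, so we can
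assign distinct absorbers to them.  This writes~$\R^n$ as an orthogonal sum
of good subspaces.
\end{proof}


\section{Density decay in bounded codimension}
\label{sec:decay}

In this section we prove Theorem~\ref{thm:decay}.  A \defi{subsphere} is
the intersection of~$S^{n-1}$ with an affine subspace.  Mutually orthogonal
radii of a subsphere of squared radius~$1 - t$ end at points with pairwise
inner product~$t$.  So we look for such a subsphere, of bounded
codimension, on which Theorem~\ref{thm:recursion} can be applied.

Fix~$I \subseteq S^{n-1}$.  Identify each subsphere~$\Sigma$ with a unit
sphere by translating and scaling.  Let~$\mu(\Sigma)$ be the relative
measure of~$I$ in~$\Sigma$ and let~$W_i(\Sigma)$ be the squared norm of the
component of~$\chi_I$ of degree~$i$.  Thus~$W_0 = \mu^2$
and~$\sum_i W_i \leq 1$.  An \defi{$s$-section} of~$\Sigma$ is a set of the
form~$\{x \in \Sigma : x \cdot u = s^{1/2}\}$, where~$u$ is a unit vector
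in these coordinates.  Taking an $s$-section multiplies the squared radius
by~$1 - s$, and a random $s$-section~$\Sigma'$
has~$\Ex\,\mu(\Sigma') = \mu(\Sigma)$.

\begin{lemma}
  \label{lem:section}
  Fix~$l \geq 0$.  If~$\Sigma'$ is a random $s$-section of~$\Sigma$, then
  \[
    \Ex\, W_l(\Sigma') = \sum_{i \geq l} \binom{i}{l} (1-s)^l s^{i-l}\,
    W_i(\Sigma) + o(1)
  \]
  as~$\dim\Sigma \to \infty$, uniformly in~$I$, $\Sigma$,
  and~$s \in [0,1/2]$.
\end{lemma}

\begin{proof}
Let~$d = \dim\Sigma + 1$.  A random pair with inner product~$r$ in a random
$s$-section is a random pair with inner product~$s + (1-s)r$ in~$\Sigma$.
Hence
\[
  \sum_l \Ex\,W_l(\Sigma')\, P^{d-1}_l(r)
  = \sum_i W_i(\Sigma)\, P^d_i(s + (1-s)r).
\]
Gegenbauer's formula~\cite[Theorem~6.7.4]{AAR} says that
$P^d_i(r) = \Ex(r + \sqrt{-1}\,(1-r^2)^{1/2}\xi)^i$, where~$\xi$ is a
coordinate of a random point of~$S^{d-2}$.  For~$r$ in a compact subset
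of~$[0,1)$, the integrand differs from~$r^i$ by~$O(|\xi|)$ uniformly
in~$i$, as one sees by treating~$|\xi| \leq 1/2$ and~$|\xi| > 1/2$
separately.  So~$\sup_i |P^d_i(r) - r^i| = O(d^{-1/2})$.

Given any sequence of instances with~$d \to \infty$, pass to a subsequence
along which~$s$ and all the~$W_i(\Sigma)$ and~$\Ex\,W_l(\Sigma')$ converge.
Their limits~$s$, $W_i$, and~$W'_l$ satisfy
$\sum_l W'_l r^l = \sum_i W_i (s + (1-s)r)^i$ for~$r \in [0,1)$.  Comparing
coefficients proves the lemma.
\end{proof}

The next lemma turns a component of degree~$2$ into a density increment
that is much larger than the loss in radius.

\begin{lemma}
  \label{lem:increment}
  For every~$\zeta > 0$, every small enough~$\tau > 0$, and every~$\Sigma$
  of large enough dimension, if~$W_2(\Sigma) > \zeta$, then~$\Sigma$ has a
  subsphere of codimension at most~$2$ on which the relative measure of~$I$
  is at least~$\mu(\Sigma) + \tau^{3/4}$ and whose squared radius is at
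  least~$1 - 2\tau$ times that of~$\Sigma$.
\end{lemma}

\begin{proof}
We start with components of degree~$1$.  Let~$d = \dim\Sigma + 1$
and~$\mu = \mu(\Sigma)$, and write the component of~$\chi_I$ of degree~$1$
as~$b\xi$, where~$b = W_1(\Sigma)^{1/2}$ and~$\xi = d^{1/2}x \cdot u$ for a
unit vector~$u$.  Then~$\Ex\xi^2 = 1$ and~$\Ex\xi^4 \leq 3$.  If~$g(\xi)$
is the relative measure of~$I$ on the level set of~$\xi$, then by Hölder's
inequality
\[
  b = \Ex[(g - \mu)\xi] \leq 3^{1/4} (\Ex|g - \mu|)^{3/4},
\]
so~$\Ex(g - \mu)_+ \geq b^{4/3}/4$.  Since
$\Pr(\xi^2 > d^{1/2}) \leq d^{-1/2}$, for~$b$ bounded away from zero there
is an $s$-section with~$s \leq d^{-1/2}$ on which the relative measure is
at least
\begin{equation}
  \label{eq:linear}
  \mu + b^{4/3}/4 - d^{-1/2}.
\end{equation}
If~$W_1(\Sigma) \geq \tau$, then this proves the lemma.

So assume that~$W_1(\Sigma) < \tau$ and take a random
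$\tau$-section~$\Sigma'$.  By Lemma~\ref{lem:section} with~$l = 0$
and~$l = 1$, for~$\tau \leq 1/4$ and large~$d$ we have
\[
  \Ex(\mu(\Sigma') - \mu)^2 \leq 3\tau^2 \qquad\text{and}\qquad
  \Ex\,W_1(\Sigma') \geq \tau\zeta.
\]
Hence there is a section with
\[
  b^2 := W_1(\Sigma') \geq \frac{\tau\zeta}{2}
  + \frac{\zeta}{6\tau}(\mu(\Sigma') - \mu)^2.
\]
Apply~\eqref{eq:linear} to~$\Sigma'$.  The total increment is at least
$b^{4/3}/4 - b(6\tau/\zeta)^{1/2} - o(1)$.
Since~$b^{1/3} \geq (\tau\zeta/2)^{1/6}$, for small~$\tau$ and large~$d$
this is at least $(\tau\zeta/2)^{2/3}/8 - o(1) \geq \tau^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let~$\omega(I) \geq \delta$, and let~$\eta$ and~$m$ be given by
Theorem~\ref{thm:recursion} for~$L = 2/\delta$ and~$\eps = 1/2$.
Choose~$\zeta \in (0,t)$ with~$24\zeta \leq \delta^2\min\{\eta, 1\}$, and
then~$\tau$ small enough for Lemma~\ref{lem:increment} and
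with~$2\tau^{1/4} \leq \zeta$.  Assume that~$n$ is large.

By averaging, some section of~$S^{n-1}$ of squared
radius~$(1-t)/(1-\zeta)$ has relative measure at least~$\delta$.  Starting
from it, apply Lemma~\ref{lem:increment} as long as possible.  This can be
done at most~$\tau^{-3/4}$ times, and it multiplies the squared radius by
at least~$1 - 2\tau^{1/4} \geq 1 - \zeta$.  We arrive at a
subsphere~$\Sigma$ with~$\mu(\Sigma) \geq \delta$
and~$W_2(\Sigma) \leq \zeta$ whose $s$-sections have squared radius
exactly~$1 - t$ for some~$s \in [0,\zeta]$.

We have~$\binom{i}{2}s^{i-2} \leq 3s$ for~$i \geq 3$.  So by
Lemma~\ref{lem:section} one of these sections~$\Sigma'$ satisfies
\[
  W_2(\Sigma') + (\mu(\Sigma') - \mu(\Sigma))^2
  \leq \zeta + 3s + s + o(1) \leq 6\zeta.
\]
Then~$\mu(\Sigma') \geq \delta/2$, and on~$\Sigma'$ the
weight~$w = \chi_I/\mu(\Sigma') \leq L$ has squared defect at
most~$24\zeta/\delta^2 \leq \eta$.  The codimension of~$\Sigma'$ is at
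most~$2 + 2\tau^{-3/4}$.  So Theorem~\ref{thm:recursion},
with~$B = \emptyset$, gives a $(k,t)$-simplex in~$I$ for
every~$k \leq n - j$, where~$j = m + 2 + \lceil 2\tau^{-3/4}\rceil$.  By
increasing~$j$ we can ensure that~$n \geq j$ is large enough for the
argument.  This proves~(i).

A $(k,1/2)$-simplex on a unit sphere is a unit $k$-simplex.  Averaging over
the unit spheres centered in a large cube therefore
gives~$\alpha(\R^n,k) \leq \alpha(S^{n-1},k,1/2)$, and~(ii) follows.
\end{proof}

To see that~(i) is sharp, suppose that~$n - k \leq j$ for a fixed~$j$.  The
span of a $(k,t)$-simplex~$\{y_1, \ldots, y_k\}$ contains a unit vector~$u$
supported on the first~$j+1$ coordinates.  All eigenvalues of the Gram
matrix of the simplex are at least~$1 - t$,
so~$\sum_i (y_i \cdot u)^2 \geq 1 - t$.  Hence the set
\[
  \{x \in S^{n-1} : x_1^2 + \cdots + x_{j+1}^2 < (1-t)/n\}
\]
avoids $(k,t)$-simplices, and its measure tends
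to~$\Pr(Q_{j+1} < 1 - t) > 0$.


\section{Explicit limits}
\label{sec:limits}

It remains to prove Theorem~\ref{thm:limits}.  The lower bounds come from
the two constructions in the introduction.  For the upper bounds we have to
find the largest sets cut out by quadratic forms.


\subsection{Orthonormal bases}

Extremal probabilities for positive semidefinite forms in Gaussian
variables were studied by Székely and Bakirov~\cite{SB}.  We need the
indefinite case as well; as in their work, we vary the coefficients.

\begin{lemma}
  \label{lem:gaussian}
  If~$\lambda \in \R^n$ is nonzero and~$X = \sum_i \lambda_i(G_i^2 - 1)$,
  then~$\Pr(X \leq 0) \leq \Pr(Q_1 \leq 1)$.
\end{lemma}

\begin{proof}
The function~$\Phi(\lambda) = \Pr(X \leq 0)$ is continuous and invariant
under positive scaling, so it has a maximizer.  Discard the zero
coefficients of this maximizer and say that~$r$ remain.  If~$r = 1$, then
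we are done.  If~$r = 2$ and~$\lambda_1 = -\lambda_2$, then~$\Phi = 1/2$,
which is not the maximum.  We show that the other cases are impossible too.

In these cases the density~$p$ of~$X$ is continuous near~$0$, jointly with
the coefficients; this follows from Fourier inversion if~$r \geq 3$ and
from polar coordinates if~$r = 2$.  Let~$Y$ be an independent exponential
variable of mean~$1$.  The density~$p_i$ of~$X + 2\lambda_iY$ has the same
continuity.  Weighting the law of~$G_i^2$ by~$G_i^2$ gives the law
of~$G_i^2 + 2Y$, so for smooth~$\psi$ with compactly supported derivative,
\[
  \frac{\partial}{\partial\lambda_i} \Ex\,\psi(X)
  = \Ex\,\psi'(X + 2\lambda_i Y) - \Ex\,\psi'(X).
\]
Letting~$\psi$ tend to~$\chi_{(-\infty,0]}$ we
get~$\partial\Phi/\partial\lambda_i = p(0) - p_i(0)$.  At the maximizer,
then,
\begin{equation}
  \label{eq:critical}
  \int_0^\infty (p(-2\lambda_i s) - p(0))\, e^{-s}\, ds = 0
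  \qquad\text{for~$i = 1$, \dots,~$r$.}
\end{equation}

A sum of independent scaled gamma variables is self-decomposable, and
self-decomposable laws are unimodal by a theorem of
Yamazato~\cite{Yamazato}.  So~$p$ is unimodal, and~$p(0) > 0$
because~$\Ex X = 0$.  If a mode is at most~$0$, then~$p \leq p(0)$
on~$(0,\infty)$, with strict inequality far out, and~\eqref{eq:critical}
excludes negative coefficients.  Likewise, if a mode is at least~$0$, then
there are no positive coefficients.  So all coefficients have the same
sign.

We claim that they are all equal.  Since~\eqref{eq:critical} is invariant
under~$\lambda \mapsto -\lambda$, we may assume for this that they are
positive.  By unimodality there is~$x_0$ such that~$g(x) = p(-x) - p(0)$ is
nonnegative on~$(0,x_0)$ and nonpositive on~$(x_0,\infty)$, and~$g$ is
negative far out.  If~$\lambda_i < \lambda_j$, then~\eqref{eq:critical}
gives
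\[
  \int_0^\infty g(x)\, e^{-x/(2\lambda_j)} (e^{-\kappa(x - x_0)} - 1)\, dx
  = 0, \qquad \kappa = \frac{1}{2\lambda_i} - \frac{1}{2\lambda_j} > 0.
\]
The integrand is nonnegative and is positive far out, a contradiction.

So~$X$ is a multiple of~$Q_r - r$ with~$r \geq 2$, and it has a log-concave
density.  By Grünbaum's inequality~\cite[Lemma~5.4]{LV}, such a variable is
at most its mean with probability at most~$1 - 1/e$.  This is less
than~$\Pr(Q_1 \leq 1)$, so~$\lambda$ is not a maximizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}(i)]
If a nonzero quadratic form~$q$ has eigenvalues~$\lambda_i$
with~$\sum_i \lambda_i = 0$, then
\[
  \omega(\{q \leq 0\}) = \Pr\Bigl(\sum_i \lambda_i(G_i^2 - 1) \leq 0\Bigr)
  \leq \Pr(Q_1 \leq 1).
\]
By Theorem~\ref{thm:structure} we
get~$\alpha(S^{n-1},n,0) \leq \Pr(Q_1 \leq 1) + \eps$ for every~$\eps > 0$
and all large~$n$.
\end{proof}


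\subsection{Proportionally many vectors}

For~$\theta \in (0,1)$ write
\[
  H(\theta) = \max_{j \geq 1} \Pr(Q_j > j/\theta).
\]
This function is increasing.  It is also continuous, since locally it is
the maximum of finitely many continuous functions.  Székely and
Bakirov~\cite{SB} proved that, if~$Q$ is a positive semidefinite quadratic
form in centered Gaussian variables with~$\Ex Q = \theta$, then
\begin{equation}
  \label{eq:sb}
  \Pr(Q > 1) \leq H(\theta).
\end{equation}
They also showed that the optimal~$j$ is~$1$
for~$1/\theta > 1.5364\ldots$.

\begin{proof}[Proof of Theorem~\ref{thm:limits}(ii)]
Let~$I_n \subseteq S^{n-1}$ contain no~$k$ orthonormal vectors,
where~$k/n \to \theta$.  Passing to a subsequence, we may assume
that~$\omega(I_n)$ converges.

Fix~$L > 1$.  By Theorem~\ref{thm:recursion}(iii), every isotropic
weight~$w \leq L$ satisfies $\int_{I_n} w\,d\omega \leq \theta + o(1)$.  By
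the minimax theorem, the maximum of this integral over such weights is
\[
  \inf_q \Bigl(\int q\,d\omega + L\int (\chi_{I_n} - q)_+\,d\omega\Bigr),
\]
where~$q$ ranges over all quadratic forms.  So there are~$L_n \to \infty$
and forms~$q_n$ such that, with~$c_n = \int q_n\,d\omega$
and~$u_n = \int (\chi_{I_n} - q_n)_+\,d\omega$, we have
$c_n + L_n u_n \leq \theta + o(1)$.  As~$c_n \geq -u_n$, it follows
that~$u_n \to 0$.  Hence the negative part of~$q_n$ tends to zero in~$L^1$
and~$\|q_n\|_1$ is bounded.  By~\eqref{eq:hyper} and Hölder's inequality,
$\|q_n\|_2$ is bounded too.

In suitable coordinates $q_n(x) = c_n + n\sum_i \lambda_{n,i}x_i^2$ on the
sphere, where~$\sum_i \lambda_{n,i} = 0$, the sum~$\sum_i \lambda_{n,i}^2$
is bounded, and~$|\lambda_{n,i}|$ decreases with~$i$.  So~$q_n$ has the
same law as
\[
  c_n + \frac{n}{Q_n} \sum_i \lambda_{n,i}(G_i^2 - 1).
\]
Pass to a subsequence along which~$c_n$, each~$\lambda_{n,i}$, and the sum
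of squares converge.  By the central limit theorem for the small
coefficients,~$q_n$ converges in law to a variable of the form
\[
  X = c + \sum_{i \geq 1} \lambda_i(G_i^2 - 1) + \sigma G_0,
\]
with~$c \leq \theta$ and~$X \geq 0$ almost surely.

Nonnegativity forces~$\sigma = 0$ and~$\lambda_i \geq 0$ for all~$i$.  It
also forces~$\lambda_1 + \cdots + \lambda_r \leq c$ for every~$r$, since
with positive probability~$G_1$, \dots,~$G_r$ are as small as we like while
the rest of the series is nonpositive.
Thus~$X = c' + \sum_i \lambda_i G_i^2$ with~$c' \geq 0$.
Approximating~$c'$ by~$c'Q_N/N$, we see that~$X$ is a limit in law of
positive semidefinite forms of mean~$c$.  So for small~$\eps > 0$,
by~\eqref{eq:sb},
\[
  \begin{split}
    \lim \omega(I_n)
    &\leq \limsup\,\bigl(\omega(\{q_n \geq 1 - \eps\}) + u_n/\eps\bigr)\\
    &\leq \Pr(X > 1 - 2\eps) \leq H(\theta/(1 - 2\eps)).
  \end{split}
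\]
Letting~$\eps \to 0$ completes the proof.
\end{proof}


\end{document}
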